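\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{An Endpoint Restriction Estimate for the Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the extension operator for the truncated cone in $\R^n$, $n\ge4$, is of weak type at the critical exponent $2(n-1)/(n-2)$. This is stronger than the cone restriction conjecture and is optimal on the Lorentz scale. The proof takes as input the restriction estimate for the paraboloid in $\R^{n-1}$, which has recently been announced in every dimension. Without this input, we prove the cone restriction conjecture in $\R^6$.
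\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of results}
We study the cone restriction problem at its critical exponent. For $n\ge4$, put
\[
Ef(x):=\int_{1\le|\xi|\le2}e^{i(x'\cdot\xi+x_n|\xi|)}f(\xi)\,d\xi,
\qquad p_0:=\frac{2(n-1)}{n-2}.
\]
The following problem goes back to Stein \cite{S}.

\begin{conjecture}\label{conj}
If $p>p_0$ and $q'\le\frac{n-2}{n}p$, then $\|Ef\|_{L^p(\R^n)}\lesssim\|f\|_q$.
\end{conjecture}

Wolff \cite{Wo} proved this for $n=4$, and Ou and Wang \cite{OW} for $n=5$. In higher dimensions X.~Wang \cite{W1} improved the partial results of \cite{OW}. For $q=p$ his range is $p>2.544\ldots$ when $n=6$, and $p>2+2.596\ldots/n+O(n^{-2})$ for large $n$.

By Nicola's slicing argument \cite{N}, Conjecture~\ref{conj} follows from the restriction conjecture for the paraboloid in $\R^{n-1}$. We use the latter in the form
\begin{equation}\label{P}
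\Big\|\int_{|\zeta|\le1}e^{i(x\cdot\zeta+t|\zeta|^2)}g(\zeta)\,d\zeta\Big\|_{L^p(\R^{n-2}\times\R)}\lesssim_p\|g\|_p
\quad\text{for all }p>p_0.\tag{P}
\end{equation}
OpenAI has announced a proof of \eqref{P} for $n=4$ \cite{O1}. According to \cite[Section 1.1]{W2}, it has also released a proof of the local smoothing conjecture in every dimension \cite{O2}, which gives \eqref{P}, and hence Conjecture~\ref{conj}, for all $n$. We have not checked these manuscripts, so we keep \eqref{P} as an explicit hypothesis wherever it is used.

Our main result goes beyond Conjecture~\ref{conj}.

\begin{theorem}\label{main}
Let $n\ge4$ and assume \eqref{P}. Then
\begin{equation}\label{weak}
\|Ef\|_{L^{p_0,\infty}(\R^n)}\lesssim\|f\|_{p_0}.
\end{equation}
Conversely, if $E$ maps $L^{p_0,a}$ boundedly to $L^{p_0,b}$, then $a\le p_0$ and $b=\infty$.
\end{theorem}

\begin{corollary}\label{cor}
Under the same hypothesis, $E$ maps $L^{q,p}$ to $L^p$ whenever $p_0<p<\infty$ and $q'=\frac{n-2}np$. Moreover, for $R\ge2$,
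\[
\sup_{\|f\|_{p_0}=1}\|Ef\|_{L^{p_0}(B_R)}\sim(\log R)^{1/p_0}.
\]
\end{corollary}

For the sphere, Besicovitch sets rule out the analogue of \eqref{weak} \cite{BCSS}. Thus \eqref{weak} is a feature of the cone, and is not inherited from its cross-sections. We know of no earlier endpoint estimate of this kind for $n\ge4$. It rests on a bilinear estimate below the critical exponent. Call $f_1,f_2$ \emph{transversal} if their supports have angular separation $\gtrsim1$.

\begin{proposition}\label{bilinear}
Let $n\ge4$ and assume \eqref{P}. There are $p,q\in(2,p_0)$ such that all transversal pairs satisfy
\begin{equation}\label{bil}
\|Ef_1\,Ef_2\|_{L^{p/2}(\R^n)}\lesssim\|f_1\|_q\|f_2\|_q.
\end{equation}
\end{proposition}

Our second theorem does not assume \eqref{P}.

\begin{theorem}\label{even}
Let $n\ge6$ be even. Then $\|Ef\|_p\lesssim\|f\|_p$ for all $p>2+\frac8{3n-2}$. For $n=6$, Conjecture~\ref{conj} holds in full.
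\end{theorem}

This improves on \cite{OW,W1} for $n=6,8,10,12,14$. It would also follow from \cite{O2}; the point is that our proof is independent of that work. We do not know how to prove \eqref{weak} in all dimensions without \eqref{P}.

The closest earlier arguments are those of Wang and Wu \cite{WW}, who combined refined decoupling \cite{BD,GIOW} with two-ends incidence estimates, and of Gan, He, Li and Wu \cite{GHLW}, who carried this method over to the wave equation. We add an energy estimate on null hyperplanes, in the spirit of \cite{Wo,T2}. It shows that little of the energy of one wave can lie where the planks of a transversal wave overlap heavily (Lemma~\ref{local}). If two transversal waves both nearly saturated \eqref{P} on the same set, this lemma would force them to behave alike at the scales $r$ and $r^2$ for every $r$. We show that this is impossible. Theorem~\ref{even} comes from the same lemma and a new bound for the number of crossings between light rays. Its proof uses Wolff's deletion scheme and light cone argument \cite{Wo}, and the high-low method of Guth, Solomon and Wang \cite{GSW}.

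\subsection{Structure of the article}
Section~\ref{prelim} contains the tools common to both theorems. Section~\ref{secbil} proves Proposition~\ref{bilinear}, and Section~\ref{secrays} proves the bound for light rays. These two sections are independent. Section~\ref{secend} completes the proofs.

\subsection{Notational Conventions}
Throughout, $N:=n-2$, so that $p_0=2+2/N$. Implicit constants may depend on $n$, on the exponents, on small parameters and on the angular separation. We write $\mathrm{RapDec}(r)$ for a quantity that is $O_M(r^{-M})$ for every $M$. The symbols $\lessapprox$ and $\approx$ are defined separately in Sections~\ref{secbil} and~\ref{secrays}.

\section{Preliminaries}\label{prelim}
\subsection{Null Coordinates}
After a finite decomposition and linear changes of variables, we may write $z=(y,x,t)\in\R\times\R^N\times\R$ and
\[
Ef(z)=\int e^{is\Phi(z,\zeta/s)}f(s,\zeta)\,ds\,d\zeta,\qquad
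\Phi(z,\omega):=y+x\cdot\omega-\tfrac t2|\omega|^2,
\]
where $f$ is supported in $\{s\sim1,\ |\zeta|\lesssim1\}$. We call $\omega=\zeta/s$ the \emph{direction}. For a cube $\tau\subset\R^N$, let $f_\tau$ be the restriction of $f$ to $\{\zeta/s\in\tau\}$. By Plancherel's theorem, $\|Ef(\cdot,t)\|_2$ is a fixed multiple of $\|f\|_2$. With $\zeta'=\zeta-s\omega_0$, the phase equals
\begin{equation}\label{phase}
s\Phi(z,\omega_0)+\zeta'\cdot(x-t\omega_0)-t|\zeta'|^2/(2s).
\end{equation}
This gives the Lorentz rescaling: if $\tilde f(s,\zeta)=f(s,s\omega_0+\vartheta\zeta)$, then
\begin{equation}\label{rescale}
Ef(z)=\vartheta^NE\tilde f\big(\Phi(z,\omega_0),\vartheta(x-t\omega_0),\vartheta^2t\big).
\end{equation}
It also gives an energy estimate. If the directions of $f$ are at distance $\gtrsim1$ from $\omega_0$, then $(s,\zeta')\mapsto(\zeta',|\zeta'|^2/2s)$ is injective with Jacobian $\sim1$ on the support. Hence, for every $c\in\R$,
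\begin{equation}\label{energy}
\int_{\{\Phi(z,\omega_0)=c\}}|Ef|^2\,dx\,dt\lesssim\|f\|_2^2.
\end{equation}

\subsection{Wave Packet Decomposition}
Fix a small $\eta>0$ and a cube $B\subset\R^n$ of side $r$. Translate $B$ to the origin. Choose smooth functions $\psi_\theta$ with $\sum\psi_\theta^2=1$ on the support of $f$, adapted to the boxes $\{s\sim1,\ |\zeta-s\omega_\theta|\lesssim r^{-1/2}\}$. Expanding $f\psi_\theta$ in a Fourier series on its box, we obtain
\[
f=\sum_Ta_T\phi_T,\qquad a_T=\langle f,\phi_T\rangle,\qquad
\sum_T|a_T|^2=\|f\|_2^2,\qquad\Big\|\sum_Tb_T\phi_T\Big\|_2^2\le\sum_T|b_T|^2.
\]
Each packet has a direction $\omega_T=\omega_\theta$ and a position $(c_T,x_T)$. By \eqref{phase}, for $|t|\lesssim r$ and all $M$,
\[
|E\phi_T(z)|\lesssim_Mr^{-N/4}\big(1+|\Phi(z,\omega_T)-c_T|+r^{-1/2}|x-x_T-t\omega_T|\big)^{-M}.
\]
We identify $T$ with the plank
\[
\{|t|\lesssim r,\ |\Phi(z,\omega_T)-c_T|\le r^\eta,\ |x-x_T-t\omega_T|\le r^{1/2+\eta}\}.
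\]
If $Q\subset B$ is a cube of side $h\in[r^{1/2},r]$, then
\begin{equation}\label{reverse}
\sum_{T\cap Q\ne\emptyset}|a_T|^2\lesssim h^{-1}\int_{r^{2\eta}Q}|Ef|^2+\mathrm{RapDec}(r)\|f\|_2^2.
\end{equation}
Indeed, for each time $t$ in $Q$, $a_T$ is a fixed multiple of $\langle Ef(\cdot,t),E\phi_T(\cdot,t)\rangle$, and $E\phi_T(\cdot,t)$ is negligible outside $r^{2\eta}Q$. Truncate $Ef(\cdot,t)$ to this cube, apply Bessel's inequality, and average in $t$.

We use refined decoupling for the cone in the following form.

\begin{theorem}[\cite{GHLW}, Theorem 2.1]\label{dec}
Let $\e>0$, let $\eta$ be small enough, and put $p=2+4/N$. Let $g=\sum_{T\in\T}b_T\phi_T$, where the planks meet $B$ and $|b_T|\sim b$. If each point of $Y\subset B$ lies in at most $\mu$ planks of $\T$, then
\[
\int_Y|Eg|^p\lesssim r^\e\mu^{2/N}b^p\,\#\T.
\]
\end{theorem}

Here we have used $\|E\phi_T\|_{L^p(|t|\lesssim r)}\sim1$. The cited statement counts the planks meeting a unit ball; the version above follows by applying it with $\eta/2$ in place of $\eta$.

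\subsection{A local bilinear estimate}
\begin{lemma}\label{local}
Let $\e>0$ and let $\eta$ be small enough. For $i=1,2$, let $g_i=\sum_{T\in\T_i}b_T\phi_T$, where the planks meet $B$ and the directions of $\T_1$ are at distance $\gtrsim1$ from those of $\T_2$. Put
\[
W_i=\sum_{T\in\T_i}|b_T|^2,\qquad w_i(Q)=\sum_{T\in\T_i,\ T\cap Q\neq\emptyset}|b_T|^2.
\]
Suppose that $|Eg_i|\ge H_i\ge r^{-O(1)}W_i^{1/2}$ on $X\subset B$. Let $I=\sum_Qw_1(Q)w_2(Q)$, summed over the cubes of the $r^{1/2}$-grid that meet $X$. Then
\[
H_1^4H_2^{2N+4}|X|^{N+2}\lesssim r^\e I^2W_2^N.
\]
\end{lemma}

\begin{proof}
Let $S=\sum_{T\in\T_2}|b_T|^21_T$ and $M>0$. Let $g_{1,Q}$ be the part of $g_1$ whose planks meet $Q$, so that $|Eg_{1,Q}|\ge H_1/2$ on $X\cap Q$. By \eqref{energy}, $\int_T|Eg_{1,Q}|^2\lesssim r^\eta w_1(Q)$ for every $T\in\T_2$. Therefore
\[
H_1^2M\,|X\cap\{S>M\}|\lesssim\sum_Q\int_Q|Eg_{1,Q}|^2S\lesssim r^\eta I.
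\]
On $X\cap\{S\le M\}$, the packets of $g_2$ with $|b_T|^2>M$ contribute negligibly, and so do those with $|b_T|\le r^{-C}W_2^{1/2}$ for a large $C$. Split the others into $O(\log r)$ classes with $|b_T|\sim b$, and apply Theorem~\ref{dec} with $\mu\sim M/b^2$. This gives
\[
H_2^{2+4/N}|X\cap\{S\le M\}|\lesssim r^{2\e}M^{2/N}W_2.
\]
Add the two bounds for the measure, optimize in $M$, and rename $\e$.
\end{proof}

\subsection{Reduction to Bilinear Estimates}
The next lemma combines the Whitney decomposition of Tao, Vargas and Vega \cite{TVV} with Bourgain's summation trick \cite{Bo}.

\begin{lemma}\label{whitney}
Let $2<p<4$, $q\le p$ and $q'=\frac N{N+2}p$. Suppose that \eqref{bil} holds with exponents $(p_1,q_1)$, where $2\le p_1<p$ and $1\le q_1<q$. Then $E$ maps $L^q$ to $L^{p,\infty}$.
\end{lemma}

\begin{proof}
Since $\|Ef\|_\infty\lesssim\|f\|_{q_1}$, \eqref{bil} also holds with exponents $(p\pm\gamma,q_1)$, for a small $\gamma>0$. Write
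\[
(Ef)^2=\sum_{\tau\sim\tau'}Ef_\tau Ef_{\tau'},
\]
where $\tau,\tau'$ are nonadjacent dyadic cubes of the same side $\vartheta$ with adjacent parents. Let $\sigma$ be the variable dual to $t$. The Fourier transform of such a term is supported where
\[
s\sim1,\qquad \operatorname{dist}(\zeta/s,\tau)\lesssim\vartheta,\qquad -\sigma-|\zeta|^2/2s\sim\vartheta^2.
\]
These regions overlap boundedly, also across scales. They carry cutoffs that are Lorentz rescalings of one bump function, and so have kernels bounded in $L^1$. Interpolating between $L^1$ and $L^2$, any collection of the terms $G=Ef_\tau Ef_{\tau'}$ satisfies
\begin{equation}\label{orth}
\Big\|\sum G\Big\|_u^u\lesssim\sum\|G\|_u^u\qquad(1\le u\le2).
\end{equation}

Put $F(\omega)=\|f(s,s\omega)\|_{L^{q_1}_s}$, and let $a_\tau$ be the $L^{q_1}$ average of $F$ over $C\tau$. By \eqref{rescale},
\[
\int|Ef_\tau Ef_{\tau'}|^{(p\pm\gamma)/2}\lesssim\vartheta^{-N-2}(\vartheta^Na_\tau)^{p\pm\gamma}.
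\]
Fix $H>0$ and put $u_\tau=\vartheta^Na_\tau/H$. Apply \eqref{orth} and Chebyshev's inequality, with $p+\gamma$ for the terms with $u_\tau\le1$ and with $p-\gamma$ for the rest. Since $Np-N-2=Np/q$ and $p\ge q$,
\begin{align*}
H^p|\{|Ef|>H\}|&\lesssim\sum_\tau(\vartheta^Na_\tau^q)^{p/q}\min(u_\tau,u_\tau^{-1})^\gamma\\
&\le\Big(\sum_\tau\vartheta^Na_\tau^q\min(u_\tau,u_\tau^{-1})^{\gamma q/p}\Big)^{p/q}.
\end{align*}
Each summand is increasing in $a_\tau$. On $\tau$ we have $a_\tau\lesssim F^*:=(\mathcal MF^{q_1})^{1/q_1}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. So the last sum is at most a constant times
\[
\int F^*(\omega)^q\sum_{\vartheta\text{ dyadic}}\min\Big(\frac{\vartheta^NF^*(\omega)}H,\frac H{\vartheta^NF^*(\omega)}\Big)^{\gamma q/p}d\omega\lesssim\|F^*\|_q^q.
\]
As $q_1<q$, this is $\lesssim\|f\|_q^q$.
\end{proof}

\section{Below the Critical Exponent}\label{secbil}
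In this section we assume \eqref{P} and prove Proposition~\ref{bilinear}. Put $G(x,t)=\|Ef(\cdot,x,t)\|_{L^2_y}$. Apply Plancherel's theorem in $y$, Minkowski's inequality, and \eqref{P} for each fixed $s$. Together with Bernstein's inequality in $y$, this gives
\begin{equation}\label{slice}
\|Ef\|_{L^p(\R^n)}\lesssim\|G\|_{L^p(\R^{n-1})}\lesssim\|f\|_p\qquad(p>p_0).
\end{equation}

\begin{lemma}\label{gain}
There is $c=c(n)>0$ with the following property. Let $f_1,f_2$ be transversal, with $\|f_i\|_\infty\le1$ and $W_i=\|f_i\|_2^2$. For $0<H_1,H_2\le1$, the set $X=\{|Ef_1|\ge H_1,\ |Ef_2|\ge H_2\}$ satisfies
\[
|X|\lesssim(H_1H_2)^{-p_0/2+c}(W_1W_2)^{1/2}.
\]
\end{lemma}

To deduce Proposition~\ref{bilinear}, take $\max(2,p_0-2c)<p<q<p_0$ and sum over dyadic $H_1,H_2$. This gives $\|Ef_1Ef_2\|_{p/2}\lesssim(W_1W_2)^{1/p}$. For general $f_i$, decompose by dyadic heights and use $\|f_i\|_{L^{p,1}}\lesssim\|f_i\|_q$, which holds because the supports are bounded.

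\begin{proof}[Proof of Lemma~\ref{gain}]
Put $\lambda=(H_1H_2)^{-1}$ and $V=|X|$. By \eqref{slice},
\[
V\lesssim\lambda^cH_i^{-p_0}W_i\qquad(i=1,2).
\]
So we may assume that $\lambda$ is large. Suppose that $V>\lambda^{p_0/2-c}(W_1W_2)^{1/2}$. We write $A\lessapprox A'$ for $A\lesssim\lambda^{Cc}A'$, where $C$ depends only on $n$, and $A\approx A'$ if also $A'\lessapprox A$. The last two inequalities give
\begin{equation}\label{tight}
W_i\approx H_i^{p_0}V\qquad(i=1,2).
\end{equation}
We shall derive a contradiction when $c$ is small.

Let $k_1\ll k_0$ be integers depending only on $n$, chosen below. Take powers of two $r_k\sim\lambda^{2^k}$, for $-k_0\le k\le k_1$, with $r_{k+1}=r_k^2$. For a dyadic cube $Q$ of side $r_k$, put
\[
\m_i(Q):=r_k^{-1}\int_{\lambda^cQ}|Ef_i|^2.
\]
We have $|\nabla Ef_i|\lesssim1$, so $|Ef_i|\ge H_i/2$ on a ball of radius $\sim H_i$ around each point of $X$. Hence $\lambda^{-O(1)}\le\m_i(Q)\lessapprox1$ whenever $Q$ meets $X$. For the same reason, by \eqref{slice}, $X$ meets at most $\lambda^{n+5}$ unit cubes.

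\smallskip
\noindent\textbf{Step 1: a scale at which $X$ is sparse.}
This step follows Tao's $\e$-removal argument \cite{T1}. Fix $\kappa$ with $2^\kappa\ge10n$, and put $k_1=2N(n+5)\kappa$. For $z\in X$, let $\nu_k(z)$ be the number of unit cubes that meet $X$ and lie in the $r_k$-cube containing $z$. Since $1\le\nu_k(z)\le\lambda^{n+5}$, some $k\in[0,k_1-\kappa]$ satisfies $\nu_{k+\kappa}(z)\le\lambda^{1/(2N)}\nu_k(z)$. Pass to a subset of $X$, of comparable measure, on which one value $k=k_*$ works. Put $r=r_{k_*}$. Each cube of side $r^{2^\kappa}$ now contains at most $\lambda^{1/(2N)}$ cubes of side $r$ that meet $X$.

Split these $r$-cubes into $O(\lambda^{1/(2N)})$ families, each $r^{2^\kappa}$-separated. For one family, consider $EE^*$, with a smooth frequency cutoff, on the union of the cubes $\lambda^cQ$. The diagonal blocks have norm $\lesssim\lambda^cr$. The kernel is $O(|z|^{-N/2})$, so the other blocks have norm $\lesssim r^{2n}r^{-2^\kappa N/2}$, and each row has $O(r^{n+5})$ of them. By Schur's test,
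\begin{equation}\label{sparse}
\sum_{Q\text{ of side }r_{k_*},\ Q\cap X\ne\emptyset}\m_i(Q)\lessapprox\lambda^{1/(2N)}W_i.
\end{equation}

\smallskip
\noindent\textbf{Step 2: the paraboloid at every scale.}
Pass to a further subset, losing a power of $\log\lambda$ in measure, so that $\m_i(Q)\sim\m_{i,k}$ for all $r_k$-cubes $Q$ that meet $X$. We still call this set $X$ and its measure $V$; both \eqref{tight} and \eqref{sparse} remain true. Let $n_k$ be the number of these cubes, and put
\[
M_{i,k}:=n_k\m_{i,k},\qquad\Gamma_{i,k}:=\frac{H_i^2V}{M_{i,k}},\qquad\Gamma_k:=\Gamma_{1,k}\Gamma_{2,k}.
\]
Since $H_i^2V\le\int_X|Ef_i|^2\lesssim r_kM_{i,k}$, and by \eqref{tight} and \eqref{sparse},
\begin{equation}\label{ends}
\Gamma_{-k_0}\lesssim r_{-k_0}^2,\qquad\Gamma_{k_*}\gtrapprox\lambda^{2/N}\lambda^{-1/N}=\lambda^{1/N}.
\end{equation}

Let $G_i$ be the function $G$ associated with $f_i$. The $r_k$-cubes lying over one $r_k$-cube $P$ of the $(x,t)$-space satisfy $\sum\m_i(Q)\lessapprox r_k^{-1}\int_{\lambda^cP}G_i^2$. For $p=p_0+c$, H\"older's inequality and \eqref{slice} give
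\[
\sum_Q\m_i(Q)^{p/2}\lessapprox r_k^{-p/2+(N+1)(p/2-1)}\|G_i\|_p^p\lessapprox W_i,
\]
because the exponent of $r_k$ equals $Nc/2$. Thus $M_{i,k}\m_{i,k}^{1/N}\lessapprox W_i$. By \eqref{tight}, this says that
\begin{equation}\label{top}
\m_{i,k}\lessapprox H_i^2\,\Gamma_{i,k}^N.
\end{equation}

\smallskip
\noindent\textbf{Step 3: from $r_k$ to $r_{k+1}$.}
In each $r_{k+1}$-cube $B$ that meets $X$, decompose $f_i$ into packets at scale $r_{k+1}$ and keep those meeting $B$. Choose $\e$ and $\eta$ so small that $r_{k_1}^{\e+2\eta}\le\lambda^c$. By \eqref{reverse}, the quantities $W_2$ and $w_i(Q)$ of Lemma~\ref{local} are $\lesssim\m_{2,k+1}$ and $\lesssim\m_{i,k}$, respectively. Apply that lemma to $X\cap B$, and sum over $B$ by H\"older's inequality. We obtain
\[
H_1^4H_2^{2N+4}V^{N+2}\lessapprox(M_{1,k}\m_{2,k})^2M_{2,k+1}^N.
\]
Insert \eqref{top} and $M_{i,k}=H_i^2V/\Gamma_{i,k}$. The powers of $H_1$, $H_2$ and $V$ cancel, leaving
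\[
\Gamma_{2,k+1}^N\lessapprox\Gamma_{2,k}^{2N}\,\Gamma_{1,k}^{-2}.
\]
Multiplying by the same inequality with the indices exchanged, we get
\[
\Gamma_{k+1}\lessapprox\Gamma_k^{2-2/N}.
\]
The scale is squared at each step, but $2-2/N<2$. Iterating from $k=-k_0$ and using the first bound in \eqref{ends}, we find
\[
\Gamma_{k_*}\lessapprox\lambda^\beta,\qquad\beta=2^{k_*+1}(1-1/N)^{k_*+k_0}\le2^{k_1+1}(1-1/N)^{k_0}.
\]
Choose $k_0$ so that $\beta\le1/(2N)$. This contradicts the second bound in \eqref{ends} once $c$ is small in terms of $n$.
\end{proof}

\section{Counting Crossings of Light Rays}\label{secrays}
In this section $N=2j$ is even. A \emph{ray} is the graph of a map
\[
\ell(t)=\big(y_\ell-\tfrac t2|\omega_\ell|^2,\ x_\ell+t\omega_\ell\big),\qquad0\le t<1,\quad|\omega_\ell|\lesssim1.
\]
Let $m$ be an integer, $\Lambda$ a power of two, and $\delta=\Lambda^{-m}$. An \emph{$i$-window} is a dyadic interval of length $\Lambda^{-i}$. A \emph{segment} is a pair $(\ell,J)$, where $J$ is a $1$-window.

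Let $\LL_1,\LL_2$ be families of $\delta^{-O(1)}$ rays, with directions at distance $\gtrsim1$ from each other. Assume that, for $\delta\le\rho\le1$, each cube of side $\rho$ contains the directions of at most $D_\alpha\rho^N$ rays of $\LL_\alpha$. Put
\[
Z:=(D_1D_2\,\#\LL_1\,\#\LL_2)^{1/2}.
\]
Given a set $\cS$ of segments, a \emph{$\rho$-crossing} is a triple $(\ell_1,\ell_2,J)$ with $\ell_\alpha\in\LL_\alpha$, $(\ell_\alpha,J)\in\cS$, and $|\ell_1(t)-\ell_2(t)|\le\rho$ for some $t\in J$. Let $I_\cS(\rho)$ be the number of $\rho$-crossings.

\begin{proposition}\label{rays}
Let $0<\e<1$. If $m$ is large in terms of $\e$, and $\Lambda$ is then large enough, there is a set $\cS$ that omits at most $\Lambda^{4/m}$ segments of each ray and satisfies
\[
I_\cS(\delta)\le\delta^{N/2-2\e}Z.
\]
\end{proposition}

\subsection{A Euclidean incidence lemma}
Let $K\ge2$, and let $P$ be a set of points $p=(X_p,h_p)\in\Z^N\times\{0,\dots,K-1\}$ with $|X_p|\lesssim K$. Let $\mathcal L$ be a set of lines $l=(a,v)\in\Z^N\times K^{-1}\Z^N$ with slopes $|v|\lesssim1$. Put $d(p,l)=|X_p-a-h_pv|$. Fix a nonempty set of pairs $(p,l)$ with $d(p,l)\lesssim1$, which we call incidences.

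\begin{lemma}\label{euclid}
Let $A\ge2+\log K$. Suppose that the following hold for all $S\ge1$.
\begin{enumerate}
\item[(a)] Each line has at least $L/A$ incidences, and each point at least $\mu/A$.
\item[(b)] For each $l$, at most $AS^{j-\e}L$ points satisfy $d(p,l)\le S$.
\item[(c)] For each $p$, at most $AS^j$ points satisfy $h_{p'}=h_p$ and $|X_{p'}-X_p|\le S$.
\item[(d)] For each $p$, at most $AS^j$ lines incident to $p$ have slopes in a given ball of radius $S/K$.
\end{enumerate}
Then $\mu L\lesssim A^{C}K^j$, where $C=C(\e)$.
\end{lemma}

\begin{proof}
Let $I$ be the number of incidences, and let $\pi:\R^N\to\R^j$ be a random orthogonal projection. The probability that $|\pi w|\le S$ is $O((S/|w|)^j)$. Call an incidence $(p,l)$ \emph{good} if two conditions hold:
\begin{itemize}
\item only $O(A^2)$ points $p'$ at the height $h_p$ satisfy $|\pi(X_{p'}-X_p)|\lesssim1$;
\item only $O(A^2)$ lines $l'$ incident to $p$ satisfy $|\pi(v'-v)|\le2/K$.
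\end{itemize}
By (c) and (d), both numbers have expectation $O(A\log K)$. Put $S=(C_1A^6)^{1/\e}$ with $C_1$ large, and
\[
\Sigma:=S^{-j}\,\#\{(p,l)\in P\times\mathcal L:|\pi(X_p-a-h_pv)|\lesssim S\}.
\]
By (b) and (a),
\[
\mathbb E\Sigma\lesssim\sum_{p,l}(S+d(p,l))^{-j}\lesssim AS^{-\e}L\,\#\mathcal L\le A^2S^{-\e}I.
\]
Fix $\pi$ so that half of the incidences are good and $\Sigma\lesssim A^2S^{-\e}I$.

Let $g$ be the indicator of the $O(1)$-neighborhood of $\{(\pi X_p,h_p)\}$ in $\R^{j+1}$, and let $\mathcal Xg(a,v)=\int g(a+hv,h)\,dh$. Let $\mathcal B\subset\R^{2j}$ be the union of the sets $\mathcal B_l=B(\pi a,1)\times B(\pi v,K^{-1})$. For a good incidence, the integrand of $\mathcal Xg$ equals $1$ on $\mathcal B_l\times\{|h-h_p|<\frac12\}$. These sets have overlap $O(A^4)$, so
\[
\int_{\mathcal B}\mathcal Xg\gtrsim A^{-4}K^{-j}I.
\]
Write $g=g_0+g_1$, where $g_0$ is the mollification of $g$ at scale $S$ in the first $j$ variables. Then $\int_{\mathcal B}\mathcal Xg_0\lesssim K^{-j}\Sigma$, which is at most half of the lower bound when $C_1$ is large. On the other hand, $|\widehat{g_1}(\zeta,\sigma)|^2\lesssim S|\zeta|\,|\widehat g(\zeta,\sigma)|^2$. By Plancherel's theorem,
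\[
\int_{\mathcal B}|\mathcal Xg_1|^2\lesssim\int\!\!\int_{|v|\lesssim1}|\widehat{g_1}(\zeta,-\zeta\cdot v)|^2\,dv\,d\zeta
\lesssim\iint\frac{|\widehat{g_1}(\zeta,\sigma)|^2}{|\zeta|}\,d\sigma\,d\zeta\lesssim S\,\#P.
\]
Since $|\mathcal B|\lesssim K^{-j}\#\mathcal L$, Cauchy--Schwarz gives $I^2\lesssim A^8SK^j\,\#\mathcal L\,\#P$. By (a), $I^2\ge A^{-2}\mu L\,\#\mathcal L\,\#P$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{rays}}
Here $\lessapprox$ and $\approx$ allow powers of $\log\Lambda$ depending on $m$. The constants $C$ in exponents depend only on $N$ and $\e$. For a large $C_*=C_*(N,\e)$, put
\[
b_k:=\Lambda^{C_*\log m}\Lambda^{-k(j-\e)}Z.
\]
We delete segments so as to achieve $I_\cS(\Lambda^{-k})\le b_k$ for $k=-1,0,\dots,m$ in turn. Later deletions preserve earlier bounds, and the case $k=m$ proves the proposition. For $k\le1$ nothing is needed, since always $I_\cS\le\Lambda\,\#\LL_1\#\LL_2\lesssim\Lambda Z$. Fix $k\ge2$ and put $\rho=\Lambda^{-k}$.

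\smallskip
\noindent\textbf{Step 1: deletion.}
The weight of a segment is the number of $\rho$-crossings that involve it. In one round, delete from each ray its $\lceil\Lambda^{3/m}\rceil$ heaviest remaining segments. Stop when $I_\cS(\rho)\le b_k$, or when a round has reduced $I_\cS(\rho)$ by a factor less than $\Lambda^{1/m}$. There are $O(m^2)$ rounds for each $k$, so each ray loses at most $\Lambda^{4/m}$ segments in all.

Suppose that we stop with $I:=I_\cS(\rho)>b_k$. We shall reach a contradiction. The bounds at the earlier scales give
\begin{equation}\label{coarse}
I_\cS(r)\le\Lambda^C(r/\rho)^{j-\e}I\qquad(\rho\le r\le\Lambda).
\end{equation}

\smallskip
\noindent\textbf{Step 2: regularization.}
To each $\rho$-crossing attach a time $t$ at which the two rays are $\rho$-close, and the dyadic $\rho$-cube $Q$ containing $(\ell_1(t),t)$. Let $\ell$ be either of its rays. For $0\le i\le k$ define:
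\begin{itemize}
\item $J_i$, the $i$-window containing $t$;
\item $\Theta_i$, the dyadic cube of side $\Lambda^i\rho$ containing $\omega_\ell$;
\item $c_i(r)$, for $i\ge1$, the number of rays of the other family that form an $r$-crossing with $\ell$ at a time in $J_i$.
\end{itemize}
When $1\le i<i'$ and $2i'\le k+i$, let $\omega_0$ be the center of $\Theta_{i'}$, and let $z_0$ be the point of $\ell$ at the left endpoint of $J_i$. The \emph{box} $U=U_{i,i'}$ of the crossing records $J_i$, $\Theta_{i'}$, the dyadic $\rho$-interval containing $\Phi(z_0,\omega_0)$, and the dyadic $\Lambda^{i'-i}\rho$-cube containing the $x$-coordinate of $z_0$.

There is a set $\Omega$ of $\gtrapprox I$ crossings with the following properties, for both choices of $\ell$. Each $c_i(r)$, for $r=\rho,\Lambda\rho,\dots,\Lambda$, is constant on $\Omega$ up to a factor $2$. Each of the maps
\[
Q,\qquad(\ell,J_i),\qquad(Q,\Theta_i),\qquad(Q,U_{i,i'}),\qquad(Q,U_{i,i'},\Theta_i)
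\]
has nonempty fibers in $\Omega$ of equal size, up to $\approx$. To see this, first pigeonhole the dyadic sizes of all the $c_i(r)$ and of all the fibers through a crossing. Then repeatedly delete any fiber that retains less than a small negative power of $\log\Lambda$ times its original size. This removes at most half of the pigeonholed set.

From now on we consider only crossings in $\Omega$, and fix the family to which $\ell$ belongs. Let $n_i$ be the fiber size of $(\ell,J_i)$. Each ray then has $\approx L_i:=n_0/n_i$ windows of level $i$. For given $Q$, each $\Theta_i$ contains $\approx\mu_i$ cubes $\Theta_0$, where $\mu_i$ depends only on $i$ and $\mu_0=1$.

Two transversal rays are $r$-close during $O(1+r\Lambda^i)$ windows of level $i$. Summing $c_i(r)$ over the $\approx I/n_i$ pairs $(\ell,J_i)$ and using \eqref{coarse}, we obtain
\begin{equation}\label{NC}
c_i(r)\le\Lambda^C(1+r\Lambda^i)(r/\rho)^{j-\e}n_i\qquad(1\le i\le k,\ \rho\le r\le\Lambda).
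\end{equation}

Say that $i<k$ is \emph{branching} if $L_{i+1}\ge\Lambda^{1/m}L_i$. The index $0$ is branching. Indeed, each remaining segment of $\ell$ has weight at most $\Lambda^{-3/m}$ times the total weight of $\ell$ before the last round. These totals sum to at most $\Lambda^{1/m}I$, so $I\lessapprox L_1\Lambda^{-2/m}I$.

\smallskip
\noindent\textbf{Step 3: light cones.}
We claim that if $i$ is branching and $i\le i'\le k$, then
\begin{equation}\label{B}
\mu_{i'}/\mu_i\le\Lambda^C\Lambda^{j(i'-i)}.
\end{equation}
Fix a pair $(Q,\Theta_{i'})$. It has at least $\Lambda^{-C}\mu_{i'}/\mu_i$ rays with $\Lambda^{i+2}\rho$-separated directions. Since $i$ is branching, each of them has an $(i+1)$-window inside $J_i$ at distance at least $\Lambda^{-i-1}$ from the times of $Q$. Losing a factor $\Lambda$, we may assume that this is the same window $J$ for all of them. Each of these rays is crossed during $J$ by $\approx n_{i+1}$ rays of the other family.

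No ray of the other family crosses two of them during $J$. Suppose it did. Write $v_\omega=(-\frac12|\omega|^2,\omega,1)$, and let $\omega',\omega''$ be the two directions and $\omega$ that of the crossing ray. Then
\[
av_{\omega'}+(b-a)v_\omega=bv_{\omega''}+O(\rho),\qquad|a|\sim|b|\ge\Lambda^{-i-1}\ge\rho.
\]
Evaluate the quadratic form $|x|^2+2yt$ on both sides. This gives $|a(b-a)|\,|\omega-\omega'|^2\lesssim\rho|b|$, so $|b-a|\lesssim\rho$. Hence $|\omega'-\omega''|\lesssim\Lambda^{i+1}\rho$, contrary to the separation.

All the crossing rays pass within $O(\Lambda^{i'-i}\rho)$ of any one of our rays during $J$. So \eqref{B} follows from \eqref{NC} at level $i+1$.

\smallskip
\noindent\textbf{Step 4: null slabs.}
We claim that if $i\ge1$ is branching, $i<i'$ and $2i'\le k+i$, then
\begin{equation}\label{A}
\frac{\mu_{i'}L_{i'}}{\mu_iL_i}\le\Lambda^C\Lambda^{j(i'-i)}.
\end{equation}
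Put $K=\Lambda^{i'-i}$, $\mu=\mu_{i'}/\mu_i$ and $L=L_{i'}/L_i$. Fix a box $U$. Along a ray $\ell$, the derivative of $\Phi(\cdot,\omega_0)$ is $-\frac12|\omega_\ell-\omega_0|^2$. Since $(\Lambda^{i'}\rho)^2\Lambda^{-i}\le\rho$, the rays of $U$ stay in one slab $\{|\Phi(\cdot,\omega_0)-c|\lesssim\rho\}$ during $J_i$. A ray of the other family meets this slab in a piece of length $O(\rho)$. Note also that $(Q,\Theta_{i'})$ determines $U$ up to $O(1)$ choices.

Let $t_0$ be the left endpoint of $J_i$, and $x_0$ a corner of the cube recorded in $U$. Introduce the coordinates
\[
X=\rho^{-1}\big(x-x_0-(t-t_0)\omega_0\big),\qquad h=\Lambda^{i'}(t-t_0).
\]
The rays of $U$ become lines $X=a+hv$ with $|a|\lesssim K$ and $|v|\lesssim1$. For each crossing with box $U$, round the center of $Q$ down to a lattice point $p$, round $(a,Kv)$ down to obtain a line $l$, and declare $(p,l)$ an incidence. We check the hypotheses of Lemma~\ref{euclid} with $A=\Lambda^C$. It is enough to consider $S\lesssim K$.

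For (a), each ray of $U$ has $\approx L$ windows of level $i'$ in $J_i$, and each pair $(Q,U)$ has $\gtrapprox\mu$ cubes $\Theta_i$.

For (b) and (c), choose for each $p$ a pair $(\ell,J_{i'})$ giving rise to it, and assign to $p$ the $\approx n_{i'}$ rays that cross $\ell$ during $J_{i'}$. Each ray of the other family is assigned to $O(1)$ points, because it meets the slab only in a short piece. Inside the slab, $y$ is determined by $(x,t)$ up to $O(\rho)$. So if $d(p,l)\le S$, the rays assigned to $p$ pass within $O(S\rho)$ of a ray representing $l$. Now \eqref{NC} at level $i$ gives (b). In the same way \eqref{NC} at level $i'$ gives (c), since $K\rho\le\Lambda^{-i'}$.

For (d), use that $i$ is branching. Each line incident to $p$ is incident to $\gtrapprox L/\Lambda$ points $p'$ with $|h_{p'}-h_p|\ge K/\Lambda$. Such a point lies on $O(\Lambda^N)$ of the lines through $p$. If the slopes lie in a ball of radius $S/K$, all these points are within $O(S)$ of one of the lines. So (d) follows from (b).

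Lemma~\ref{euclid} now gives \eqref{A}.

\smallskip
\noindent\textbf{Step 5: conclusion.}
Put $\chi_i=\mu_iL_i\Lambda^{-ji}$, so that $\chi_0=1$. Let $i$ be branching. If $i\ge1$, let $i'$ be the last branching index in $[i,(k+i)/2]$; if $i=0$, let $i'=0$. By \eqref{A}, $\chi_{i'}\le\Lambda^C\chi_i$. Let $i''$ be the next branching index after $i'$, or $k$ if there is none. Then $L_{i''}\lessapprox\Lambda^2L_{i'}$, so \eqref{B} gives $\chi_{i''}\le\Lambda^C\chi_{i'}$. For $i\ge1$ we have $k-i''<(k-i)/2$. Starting from $0$, we therefore reach $k$ in $O(\log m)$ steps, and
\[
\mu_kL_k\le\Lambda^{C\log m}\rho^{-j}.
\]

This holds for both families, which we now distinguish by superscripts. There are $\lessapprox L_k^{(1)}\#\LL_1$ pairs $(\ell_1,Q)$, and each $Q$ has $\lessapprox\mu_k^{(2)}D_2\rho^N$ rays $\ell_2$. Hence
\[
I\lessapprox L_k^{(1)}\mu_k^{(2)}D_2\rho^N\#\LL_1.
\]
The geometric mean of this bound and the symmetric one is $I\le\Lambda^{C\log m}\rho^{N-j}Z$. Since $N-j=j$ and $C$ does not depend on $C_*$, this contradicts $I>b_k$ when $C_*$ is large.\qed

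\section{Completing the Proofs}\label{secend}
\subsection{The endpoint}
The pair $p=q=p_0$ satisfies $q'=\frac N{N+2}p$, and $2<p_0\le3$. So \eqref{weak} follows from Proposition~\ref{bilinear} and Lemma~\ref{whitney}.

Real interpolation with $E:L^1\to L^\infty$ gives the first assertion of Corollary~\ref{cor}. For the upper bound in the second, let $\|f\|_{p_0}=1$. Each of the $O(\log R)$ dyadic heights between $R^{-n}$ and $O(1)$ contributes $O(1)$ to $\int_{B_R}|Ef|^{p_0}$, and so do all the smaller heights together.

For the converse statements, first let $f$ be a nonnegative smooth bump. By stationary phase, $|Ef|\gtrsim t^{-N/2}$ when $t$ is large, $x/t$ lies in a fixed small ball, and $|y+|x|^2/2t|$ is small. This set has measure $\sim t^N$ at time $t$. Hence $\int_{B_R}|Ef|^{p_0}\gtrsim\log R$, and $Ef\notin L^{p_0,b}$ for $b<\infty$.

Next take disjoint cubes $\tau_1,\dots,\tau_M$ of directions, with $\tau_i$ of side $2^{-i}$, and put $A_i=2^{iN/p_0}$. For a very small $H$, divide $\tau_i$ into cubes $\theta$ of side $\vartheta_i$, where $A_i\vartheta_i^N\sim H$. On the sector over $\theta$, let $f$ be $A_i$ times a modulation. By \eqref{rescale}, $|Ef_\theta|\gtrsim H$ on a plank of volume $\sim\vartheta_i^{-N-2}$. Each $Ef_\theta$ tends to zero at infinity, so we may choose the modulations to move these planks far enough apart that there is no cancellation. Then
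\[
|\{|Ef|\gtrsim H\}|\gtrsim\sum_i2^{-iN}\vartheta_i^{-2N-2}\sim MH^{-p_0},\qquad\|f\|_{L^{p_0,a}}\sim M^{1/a}.
\]
Letting $M\to\infty$ shows that $a\le p_0$. This proves Theorem~\ref{main} and Corollary~\ref{cor}.

\subsection{Even dimensions}
Let $n\ge6$ be even, and put
\[
p=2+\frac8{3n-2}=\frac{3N+8}{3N/2+2}\ge p_0.
\]
Let $\mathcal W_R(f)^2=\sup_\theta|\theta|^{-1}\|f_\theta\|_2^2$, over cubes $\theta$ of side $R^{-1/2}$. Let $A(R)$ be the best constant in
\[
\int_{0\le t\le R}|Ef|^p\le A(R)\|f\|_2^2\,\mathcal W_R(f)^{p-2},
\]
for $f$ supported in $\{1\le s\le2,\ \zeta/s\in[0,1)^N\}$. Allowing a larger fixed support changes $A(R)$ by a bounded factor. We prove $A(R)\lesssim_\e R^\e$ by induction on $R$.

Normalize $\mathcal W_R(f)=1$. Divide $[0,1)^N$ into cubes $\tau$ of side $1/K$, for a large constant $K$. As in \cite{BG},
\[
|Ef|\lesssim\max_\tau|Ef_\tau|+K^N\max_{\tau_1,\tau_2\text{ nonadjacent}}\min_i|Ef_{\tau_i}|.
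\]
By \eqref{rescale} and $p\ge p_0$, the first term contributes at most $CA(R/K^2)\|f\|_2^2$, with $C$ independent of $K$.

For the second term, fix $\tau_1,\tau_2$ and decompose $f_{\tau_i}$ into packets at scale $R$. Each plank meets $O(1)$ cubes of side $R$. So we may work in one such cube $B$, keep only the packets that meet it, and replace $\|f\|_2^2$ by their total mass $W=\sum|a_T|^2$. Discard the packets with $|a_T|\le R^{-C}$. At the cost of a power of $\log R$, assume that the remaining packets of $f_{\tau_i}$ satisfy $|a_T|\sim a_i$.

Choose $\e_1\ll\e$, then $m$ large in terms of $\e_1$, then $\eta\ll\e_1$. Take $\delta=\Lambda^{-m}\sim R^{-1/2+2\eta}$. After dilation by $R^{-1}$, the central lines of the planks form two families of rays with $D_i\lesssim a_i^{-2}$ and $\#\LL_i\lesssim a_i^{-2}W$. Apply Proposition~\ref{rays} with $\e_1$. For each $1$-window $J$, let $g_{i,J}$ be the sum of the packets of $f_{\tau_i}$ whose segment over $J$ lies in $\cS$, and let $g'_{i,J}$ be the sum of the others. For $t\in RJ$,
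\[
\min_i|E(g_{i,J}+g'_{i,J})|\le|Eg'_{1,J}|+|Eg'_{2,J}|+\min_i|Eg_{i,J}|.
\]
We have $\sum_J\|g'_{i,J}\|_2^2\lesssim\Lambda^{4/m}W$ and $\mathcal W_{R/\Lambda}(g'_{i,J})\lesssim1$. So the first two terms contribute $O(\Lambda^{4/m}A(R/\Lambda)W)$.

For the last term, let $H\ge R^{-C}$, and let $X$ be the set of points of $B$ with $t\in RJ$ and $\min_i|Eg_{i,J}|\ge H$. Two planks from different families that meet the same $R^{1/2}$-cube of $X$ give a $\delta$-crossing, and they share $R^{O(\eta)}$ such cubes. Hence the quantity $I$ of Lemma~\ref{local} satisfies
\[
I\lesssim R^{O(\eta)}a_1^2a_2^2\,I_\cS(\delta)\lesssim R^{-N/4+O(\e_1)}W.
\]
That lemma and conservation of energy give
\[
H^{2N+8}|X|^{N+2}\lesssim R^{-N/2+O(\e_1)}W^{N+2},\qquad H^2|X|\lesssim RW.
\]
Multiply the first inequality by the power $N/2$ of the second. The result is $H^p|X|\lesssim R^{O(\e_1)}W$. Heights below $R^{-C}$ are handled by conservation of energy alone. Summing over dyadic $H$ and over the $\Lambda\le R^{\e_1}$ windows, we conclude that
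\[
A(R)\le CA(R/K^2)+C_{K,\e}(\log R)^{C}\big(\Lambda^{4/m}A(R/\Lambda)+R^{\e/2}\big).
\]
Since $4/m<\e$ and $\Lambda$ is a positive power of $R$, the induction closes once $K$ is large in terms of $\e$.

As $\mathcal W_R(f)\lesssim\|f\|_\infty$, a decomposition by dyadic heights gives $\|Ef\|_{L^p(B_R)}\lesssim_\e R^\e\|f\|_p$. Tao's $\e$-removal lemma \cite{T1}, applied to the cone as in \cite{OW,W1}, turns this into the global diagonal estimate for every larger exponent. This is the first assertion of Theorem~\ref{even}.

Finally let $n=6$. Then \eqref{bil} holds for all $p=q>5/2$. By Wolff's theorem \cite{Wo}, it also holds for $q=2$ and $p>8/3$. The line $q'=\frac23p$ joins $(p,q)=(5/2,5/2)$ to $(3,2)$. Bilinear interpolation therefore gives the hypothesis of Lemma~\ref{whitney} at each point of this line with $5/2<p<3$. Marcinkiewicz interpolation with $E:L^1\to L^\infty$ gives the strong estimate on the whole line for $p>5/2$, and H\"older's inequality gives the rest of Conjecture~\ref{conj}.\qed

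\begin{thebibliography}{GHLW}
\bibitem[BCSS]{BCSS} W. Beckner, A. Carbery, S. Semmes and F. Soria, \emph{A note on restriction of the Fourier transform to spheres}, Bull. London Math. Soc. 21 (1989).
\bibitem[Bo]{Bo} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris 301 (1985).
\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem[BG]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem[GHLW]{GHLW} S. Gan, D. He, X. Li and S. Wu, \emph{On local smoothing estimates for wave equations}, arXiv:2502.05973.
\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem[GSW]{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019).
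\bibitem[N]{N} F. Nicola, \emph{Slicing surfaces and the Fourier restriction conjecture}, Proc. Edinb. Math. Soc. 52 (2009).
\bibitem[O1]{O1} OpenAI, \emph{Diagonal Fourier extension for positively curved surfaces in three dimensions}, manuscript, September 2026.
\bibitem[O2]{O2} OpenAI, manuscript on the local smoothing conjecture in every dimension, 2026, as reported in \cite[Section 1.1]{W2}.
\bibitem[OW]{OW} Y. Ou and H. Wang, \emph{A cone restriction estimate using polynomial partitioning}, J. Eur. Math. Soc. 24 (2022).
\bibitem[S]{S} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. 35 (1979).
\bibitem[T1]{T1} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).
\bibitem[T2]{T2} T. Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. 238 (2001).
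\bibitem[TVV]{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\bibitem[WW]{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.
\bibitem[W1]{W1} X. Wang, \emph{On cone restriction estimates in higher dimensions}, arXiv preprint, 2024.
\bibitem[W2]{W2} X. Wang, \emph{Restriction estimates using multilinear Kakeya}, arXiv:2610.17752.
\bibitem[Wo]{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\end{thebibliography}
\end{document}
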